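\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sn}{\mathsf{s}}
\newcommand{\cs}{\mathsf{c}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title[Modified KdV equation]{Global well-posedness of the real modified KdV equation with scaling-critical initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the real modified KdV equation, focusing or defocusing, is globally well-posed in the scaling-critical space $H^{-1/2}(\R)$, for data of any size. The flow also extends to the critical Besov spaces $B^{-1/2}_{2,r}$, $r<\infty$, to all integrable data, and to all finite measures (with atoms smaller than $\pi/2$ in the focusing case). If the measure vanishes on the right half-line, the solution is given by Hankel determinants and is meromorphic in $x$ for $t>0$.
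\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Two developments lie behind this paper. One is the search for the lowest regularity at which an integrable equation defines a flow \cite{HKV,KV}. The other is the inverse scattering transform (IST) for singular KdV data built by Grudsky, Remling and Rybkin \cite{GRR}. We use the idea of the second to settle an endpoint left open by the first.

We study the Cauchy problem for the modified Korteweg--de Vries (mKdV) equation on the line,
\begin{equation}\label{mKdV}
\begin{cases}
\partial_tu+\partial_x^3u=6\sigma u^2\partial_xu,\\
u(x,0)=q(x),
\end{cases}
\end{equation}
with real $q$. It is defocusing for $\sigma=1$ and focusing for $\sigma=-1$. The symmetry
\begin{equation}\label{scale}
u(x,t)\mapsto K^{-1}u(x/K,t/K^3)
\end{equation}
preserves the norm of the data in $\dot H^{-1/2}$ and in $L^1$, so these spaces are critical.

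Let $\cS$ be the real Schwartz class. For $q\in\cS$ let $a(\lambda)$, $\re\lambda>0$, be the reciprocal transmission coefficient, recalled in Section \ref{s:weyl}. For $A,K>0$ put
\[
\cS(A,K)=\bigl\{q\in\cS:\ \bigl|\log|a(\kappa)|\bigr|\le A\ \text{ for all real }\kappa\ge K\bigr\}.
\]
Our data are subject to

\begin{hypothesis}\label{hyp}
For some $A$ and $K$, the distribution $q$ lies in the closure $\mathcal X(A,K)$ of $\cS(A,K)$ in $H^{-1}(\R)$.
\end{hypothesis}

The condition is phrased through $a$ because $a$ is conserved. We show that it holds for
\begin{enumerate}
\item[(i)] every $q\in H^{-1/2}(\R)$ and, more generally, every $q$ in the closure of $\cS$ in the Besov space $B^{-1/2}_{2,\infty}$;
\item[(ii)] every finite measure $q$, provided, when $\sigma=-1$, that its atoms are smaller than $\pi/2$ in modulus.
\end{enumerate}
Our main result, Theorem \ref{main}, says that the Schwartz flow of \eqref{mKdV} extends continuously to $\mathcal X(A,K)$, and that it extends continuously to all of $H^{-1/2}(\R)$ in the norm of that space. No smallness is assumed.

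The method of \cite{GRR} dispenses with scattering data on the continuous spectrum. There the singular part of the potential is gauged away by means of its primitive. The resulting Weyl function is analytic off the spectrum, obeys uniform bounds, and is continuous under rather weak convergence of potentials. One can then pass to the limit from smooth data, the inverse problem being controlled by a Hankel operator. We follow this plan, with a nonlinear primitive of $q$ as the gauge. The Hankel operator of \cite{GRR} requires $q$ to vanish on a half-line, because the factor $e^{i(8k^3t+2kx)}$ in its symbol decays along lines above the real axis only. For general $q$ we use instead the fact that the Weyl solutions at two different times are linked by an entire matrix function. Liouville's theorem then does the work of the bound $\|\mathbb H\|<1$ in \cite{GRR}. The Hankel operator returns in Theorem \ref{dyson}.

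We now review earlier work. Problem \eqref{mKdV} is locally well-posed in $H^s$ for $s\ge1/4$ \cite{KPV93}, and globally so in the same range \cite{CKSTT,Guo,Kish}. Below $1/4$ the flow is not uniformly continuous \cite{KPV01,CCT}. Gr\"unrock and Vega \cite{GV} came arbitrarily close to criticality, locally in time, in Fourier--Lebesgue spaces. Koch and Tataru \cite{KT} and Killip, Vi\c san and Zhang \cite{KVZ} obtained a priori bounds for $s>-1/2$.

The best result in Sobolev spaces is due to Harrop-Griffiths, Killip and Vi\c san \cite{HKV}: the Schwartz flow extends continuously to $H^s(\R)$ for every $s>-1/2$. They also show that the endpoint fails for the complex-valued equation, by norm inflation, and that the $H^{-1/2}$ norm of a real focusing solution is not controlled by that of its data. These examples do not decide whether the real equation has a continuous flow on $H^{-1/2}$. As far as we know, this has been open even for small data.

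The critical results known to us concern self-similar solutions and their perturbations \cite{PV,CCV,CC}. They are motivated by the Goldstein--Petrich flow of planar curves \cite{GP}, in which $2u$ is the curvature and an atom of $q$ is a corner. We know of no earlier treatment of general $L^1$ or measure data for \eqref{mKdV}.

Some further ingredients are borrowed. Besov norms were built from $\log a(\kappa)$ in \cite{KVZ}; see also \cite{KT}, and \cite{BD} for large defocusing data. Equation \eqref{prufer} below is the Riccati equation behind Wadati's B\"acklund transformation \cite{Wad}. The action of integrable flows on Weyl functions by entire matrices is studied in \cite{Rem}. Liouville arguments are a standard route to uniqueness in inverse problems \cite{BC,Ben}.

Section \ref{s:weyl} introduces the Weyl matrix and proves its bounds and continuity. Section \ref{s:data} supplies the estimates needed for (i) and (ii). Section \ref{s:ist} shows that continuity of the Weyl matrix propagates in time. Section \ref{s:main} contains the main results.

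\section{The Jost solutions and the Weyl matrix}\label{s:weyl}

Let $e_1,e_2$ be the standard basis of $\mathbb C^2$, and let
\[
J=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad S=\begin{pmatrix}0&1\\ \sigma&0\end{pmatrix}.
\]
Write $(\sn,\cs)=(\sinh,\cosh)$ if $\sigma=1$ and $(\sn,\cs)=(\sin,\cos)$ if $\sigma=-1$. Then $JS=-SJ$, $S^2=\sigma$, and $e^{yS}=\cs(y)+\sn(y)S$.

For $q\in\cS$ consider the Zakharov--Shabat system
\begin{equation}\label{ZS}
\partial_x\psi=(\lambda J+qS)\psi,\qquad \lambda\in\Pi:=\{\re\lambda>0\}.
\end{equation}
The usual spectral parameter is $k=i\lambda$. We recall some standard facts \cite{AKNS,BC}. There are unique solutions $e^{\lambda x}N_-$ and $e^{-\lambda x}N_+$ with $N_-(-\infty)=e_1$ and $N_+(+\infty)=e_2$. They are analytic in $\lambda$, and the limits are locally uniform in $\lambda$. The function $a(\lambda)=\det(N_-,N_+)$ does not depend on $x$, and
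\[
N_-(+\infty)=ae_1,\qquad N_+(-\infty)=ae_2 .
\]
The scaling \eqref{scale} replaces $a(\lambda)$ by $a(K\lambda)$, so it maps $\cS(A,K)$ onto $\cS(A,1)$. We carry out computations for $N_-$; those for $N_+$ are their mirror images.

If $N_-=(n_1,n_2)^T$, then $D=|n_1|^2-\sigma|n_2|^2$ satisfies $\partial_xD=4\sigma\re\lambda\,|n_2|^2$. Hence $D$ moves monotonically from $1$ to $|a|^2$, and
\begin{equation}\label{alpha}
\alpha(\lambda):=\sigma\log|a(\lambda)|\ge0,\qquad\lambda\in\Pi .
\end{equation}
Note that $D$ is unchanged if $N_-$ is multiplied by $e^{yS}$ with $y\in\R$.

For real $\lambda=\kappa>0$ the Jost solutions are real, and we introduce Pr\"ufer variables by
\[
N_-=\rho_-^\kappa\,e^{\phi_-^\kappa S}e_1,\qquad N_+=\rho_+^\kappa\,e^{\phi_+^\kappa S}e_2 .
\]
Here $\rho_\pm^\kappa>0$, and $\phi_\pm^\kappa$ is smooth in $(x,\kappa)$ and vanishes at $x=\pm\infty$. Substitution into \eqref{ZS} gives
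\begin{gather}
\partial_x\phi_\mp^\kappa\pm\kappa\,\sn(2\phi_\mp^\kappa)=q,\label{prufer}\\
\log\rho_-^\kappa=2\sigma\kappa\int_{-\infty}^x\sn(\phi_-^\kappa)^2,\qquad
\log\rho_+^\kappa=2\sigma\kappa\int_x^{\infty}\sn(\phi_+^\kappa)^2,\label{rho}\\
\alpha(\kappa)=2\kappa\|\sn(\phi_\pm^\kappa)\|_2^2,\qquad
a(\kappa)=\rho_-^\kappa\rho_+^\kappa\,\cs(\phi_+^\kappa-\phi_-^\kappa).\label{trace}
\end{gather}
In \eqref{prufer} the potential is not multiplied by a function of $\phi$. This is a consequence of $q$ being real, and it is what allows us to reach the endpoint.

Let $G_\kappa(x)=e^{-2\kappa x}1_{x>0}$, the kernel of $(\partial_x+2\kappa)^{-1}$, and let
\[
E_\kappa(q)=\kappa\|G_\kappa*q\|_2^2=\int\frac{\kappa\,|\hat q(\xi)|^2}{\xi^2+4\kappa^2}\,d\xi .
\]
Each $E_\kappa^{1/2}$ is an equivalent norm on $H^{-1}$, and $E_\kappa\le2E_{\kappa'}$ if $1/2\le\kappa/\kappa'\le2$. In terms of the Littlewood--Paley pieces $q_l$ we have $E_{2^j}(q)\simeq\sum_{l\ge0}2^{-|j-l|}2^{-l}\|q_l\|_2^2$. Therefore, as in \cite{KVZ},
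\begin{equation}\label{besov}
\|q\|_{B^{-1/2}_{2,r}}\simeq\bigl\|\bigl(E_{2^j}(q)^{1/2}\bigr)_{j\ge0}\bigr\|_{\ell^r},\qquad1\le r\le\infty .
\end{equation}
Recall that $B^{-1/2}_{2,2}=H^{-1/2}$.

In the rest of this section the constants in $\lesssim$ depend only on $A$. We set
\[
\gamma=\frac{e^{-2A}}{2+4A},\qquad p=1+\gamma,\qquad p'=\frac p{p-1}>2,\qquad
\beta(y)=\max_{|y'|\le|y|}|\cs(2y')-1| .
\]

\begin{lemma}\label{apriori}
Let $q\in\cS(A,1)$ and $\kappa\ge1$, and let $\phi^\kappa$ be either of $\phi_\pm^\kappa$. Then
\begin{enumerate}
\item[(1)] $|\partial_\kappa\phi^\kappa|\lesssim1/\kappa$, and $|\partial_\kappa\phi^\kappa|\le(1-\gamma)/(2\kappa)$ if $\sigma=1$;
\item[(2)] $\|\phi^\kappa\|_r\lesssim r\kappa^{-1/r}$ for $2\le r<\infty$;
\item[(3)] $E_\kappa(q)\lesssim1$;
\item[(4)] $\|\beta(\phi^\kappa)\|_{L^1\cap L^p}\lesssim1$ for $1\le\kappa\le2$.
\end{enumerate}
\end{lemma}

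\begin{proof}
Take $\phi=\phi_-^\kappa$ and put $P=(\rho_-^\kappa)^2e^{2\kappa x}$, so that $\partial_xP=2\kappa\cs(2\phi)P$. Differentiating \eqref{prufer} in $\kappa$ gives $\partial_x(P\partial_\kappa\phi)=-P\sn(2\phi)$. Since $\partial_\kappa\phi$ is bounded near $-\infty$,
\begin{equation}\label{dphi}
\partial_\kappa\phi(x)=-\int_{-\infty}^x\frac{P(y)}{P(x)}\,\sn(2\phi(y))\,dy .
\end{equation}
As $\rho_-^\kappa$ stays between $1$ and $|a(\kappa)|$,
\begin{equation}\label{Pratio}
e^{-2A}G_\kappa(x-y)\le \frac{P(y)}{P(x)}\le e^{2A}G_\kappa(x-y),\qquad y<x .
\end{equation}
We have $|\sn(2\phi)|\le2|\sn(\phi)|+2\sn(\phi)^2$, and $\|\sn(\phi)\|_2^2\le A/(2\kappa)$ by \eqref{trace}. Young's inequality gives the following bound for $r=2$ and $r=\infty$, and interpolation gives it in between:
\begin{equation}\label{young}
\|\partial_\kappa\phi\|_r\lesssim\bigl\|G_\kappa*|\sn(2\phi)|\bigr\|_r\lesssim\kappa^{-1-1/r}.
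\end{equation}
This proves the first part of (1).

For large $\kappa$, \eqref{prufer} keeps $\phi$ in the interval around $0$ on which $|\sn(2\phi)|\le\|q\|_\infty/\kappa$. So $\phi^\kappa\to0$ as $\kappa\to\infty$, and integrating \eqref{young} over $(\kappa,\infty)$ yields (2). Statement (3) follows from (2), \eqref{young} and the identity
\[
G_\kappa*q=\phi-2\kappa G_\kappa*\phi+\kappa G_\kappa*\sn(2\phi).
\]

Let $\sigma=1$, and let $d\nu=2\kappa G_\kappa(x-y)\,dy$, which is a probability measure. Insert $|\sinh2\phi|=\cosh2\phi-e^{-2|\phi|}$ into \eqref{dphi}. The equation for $P$, \eqref{Pratio} and Jensen's inequality give
\[
2\kappa|\partial_\kappa\phi(x)|\le1-e^{-2A}\int e^{-2|\phi|}\,d\nu\le1-e^{-2A}\Bigl(\int e^{2|\phi|}\,d\nu\Bigr)^{-1}.
\]
Since $e^{2|\phi|}\le2+4\sinh^2\phi$, the last integral is at most $2+4A$. This completes (1).

If $\sigma=-1$, then $\beta(\phi)\le2\min(\phi^2,1)$, and (4) follows from (2). If $\sigma=1$, then $\beta(\phi)=2\sinh^2\phi$ is bounded in $L^1$ by \eqref{trace}. For $\tau\ge\kappa$, (1) gives $\beta(\phi^\kappa)\le\tau^{1-\gamma}e^{2|\phi^\tau|}$. By (2), the set where $\beta(\phi^\kappa)>e^2\tau^{1-\gamma}$ therefore has measure $\lesssim1/\tau$. As $p<1/(1-\gamma)$, (4) follows.
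\end{proof}

By (3) and interpolation, all the norms $H^s$ with $-1\le s<-1/2$ have the same Cauchy sequences in $\cS(A,1)$.

The Jost solutions themselves are not uniformly controlled on $\cS(A,1)$, since $\phi_-^1$ is not uniformly bounded. We gauge this function away.

\begin{definition}[Weyl matrix]
For $q\in\cS$ and $\lambda\in\Pi$ we set
\[
W(x,\lambda)=e^{-\phi_-^1(x)S}\,\bigl(N_-(x,\lambda),\,N_+(x,\lambda)\bigr).
\]
\end{definition}

Thus $W$ is analytic in $\lambda$ and $\det W=a$. For $\kappa>0$,
\begin{equation}\label{Wreal}
W(x,\kappa)=\Bigl(\rho_-^\kappa e^{(\phi_-^\kappa-\phi_-^1)S}e_1,\ \rho_+^\kappa e^{(\phi_+^\kappa-\phi_-^1)S}e_2\Bigr).
\end{equation}

\begin{theorem}\label{bounds}
If $q\in\cS(A,1)$, then for all $x\in\R$
\begin{align}
\|W(x,\lambda)\|^2&\lesssim\bigl(1+|a(\lambda)|^2\bigr)\frac{|\lambda+1|^2}{\re\lambda},&&\lambda\in\Pi,\label{W1}\\
\|W(x,\kappa)\|^2&\lesssim\kappa^{1-\gamma},&&\kappa\ge1.\label{W2}
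\end{align}
These matrices form a normal family on $\Pi$.
\end{theorem}

\begin{proof}
If $\sigma=-1$, the gauge factor is a rotation and $D\le1$. Both columns of $W$ then have length at most $1$, and all claims follow.

Let $\sigma=1$, and let $(w_1,w_2)^T$ be the first column of $W$. Then $1\le|w_1|^2-|w_2|^2\le|a|^2$. So $w_2/w_1$ maps $\Pi$ into the unit disk, and it vanishes at $\lambda=1$. By the Schwarz lemma,
\[
1-|w_2/w_1|^2\ge\frac{4\re\lambda}{|\lambda+1|^2},
\]
which proves \eqref{W1} for this column. The same argument bounds $e^{-\phi_+^1S}N_+$. By \eqref{trace} we have $\cosh(\phi_+^1-\phi_-^1)\le e^A$, so \eqref{W1} holds for the second column too.

The last inequality, \eqref{Wreal} and Lemma \ref{apriori}(1) give \eqref{W2}. Finally, $\alpha$ is nonnegative and harmonic with $\alpha(1)\le A$, so $a$ is locally bounded by Harnack's inequality.
\end{proof}

The next statement plays the role that the continuity of the $m$-function plays in \cite[Theorem 2.1]{GRR}. A tilde marks quantities that belong to $\tilde q$.

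\begin{theorem}\label{cont}
Let $q,\tilde q\in\cS(A,1)$ and $\varepsilon=\|q-\tilde q\|_{H^{-1/2-1/p'}}$. Then
\begin{gather}
\|W(x,\kappa)-\tilde W(x,\kappa)\|\lesssim\varepsilon,\qquad x\in\R,\quad1\le\kappa\le2,\label{direct}\\
\|q-\tilde q\|_{H^{-1}}\lesssim\|\phi_-^1-\tilde\phi_-^1\|_{L^2\cap L^{p'}}.\label{inverse}
\end{gather}
\end{theorem}

\begin{proof}
Drop the indices from $\phi_-^\kappa$ and put $z=\phi-\tilde\phi$. By \eqref{prufer},
\[
\partial_xz+2\kappa z+bz=q-\tilde q,\qquad |b|\le2\kappa\bigl(\beta(\phi)+\beta(\tilde\phi)\bigr).
\]
Lemma \ref{apriori}(4) gives $\|b\|_{L^1\cap L^p}\lesssim1$. Since $L^1\subset H^{-1}$, this proves \eqref{inverse}.

Let $y=(\partial_x+2\kappa)^{-1}(q-\tilde q)$. By the Sobolev embedding, $\|y\|_{L^2\cap L^{p'}}\lesssim\varepsilon$. The difference $w=z-y$ vanishes at $-\infty$ and solves $\partial_xw+(2\kappa+b)w=-by$. Therefore $|w|\le e^{\|b\|_1}G_\kappa*|by|$, and
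\[
\|w\|_{L^2\cap L^\infty}\lesssim\|by\|_1\lesssim\varepsilon .
\]
In particular $\|z\|_{L^2\cap L^{p'}}\lesssim\varepsilon$. We have $(\sn^2)'(y')=\sn(2y')$ and $|\sn(2y')|\le2|y'|+\beta(y')$ for real $y'$. Hence
\[
\|\sn(\phi)^2-\sn(\tilde\phi)^2\|_1\lesssim\|z\|_2+\|z\|_{p'}\lesssim\varepsilon ,
\]
and $|\rho_-^\kappa-\tilde\rho_-^\kappa|\lesssim\varepsilon$ by \eqref{rho}. The same estimates hold for $\phi_+^\kappa$ and $\rho_+^\kappa$, with $(\partial_x-2\kappa)^{-1}$ in the definition of $y$.

The operators $(\partial_x\pm2\kappa)^{-1}-(\partial_x+2)^{-1}$ map $H^{-1}$ to $H^1\subset L^\infty$. Together with the $L^\infty$ bounds on $w$, this shows that the angles $\phi_\pm^\kappa-\phi_-^1$ for $q$ and for $\tilde q$ differ by $O(\varepsilon)$, uniformly in $x$. For $\sigma=1$ these angles are bounded, and for $\sigma=-1$ the matrices $e^{yS}$ are rotations. So \eqref{direct} follows from \eqref{Wreal}.
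\end{proof}

\section{Critical initial data}\label{s:data}

We need two criteria for membership in $\cS(A,K)$. The first compares the conserved quantity $\alpha(\kappa)$ with $E_\kappa$, with no logarithmic loss.

\begin{lemma}\label{small}
There is an absolute constant $\delta>0$ with the following property. If $q\in\cS$ and $E_\tau(q)\le\delta^2$ for all $\tau\ge\kappa$, then
\[
\tfrac32E_\kappa(q)\le\alpha(\kappa)\le\tfrac52E_\kappa(q).
\]
\end{lemma}

\begin{proof}
All constants in this proof are absolute. The scaling \eqref{scale} replaces $E_\tau$ by $E_{K\tau}$, so we may take $\kappa=1$.

Put $v=G_1*q$, so that $\|v\|_2^2=E_1(q)\le\delta^2$. Its Littlewood--Paley pieces obey $\|v_j\|_2\lesssim\min(\|v\|_2,2^{-j/2}\delta)$. We apply Bernstein's inequality and split the sum where the two bounds meet:
\[
\|v\|_r\lesssim\sum_{j\ge0}2^{j(1/2-1/r)}\min(\|v\|_2,2^{-j/2}\delta)\lesssim r\,\delta^{1-2/r}\|v\|_2^{2/r},\qquad r\ge4 .
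\]
Expanding the exponential in a power series, we obtain for small $\delta$
\begin{equation}\label{expint}
\int|v|^me^{4|v|}\,dx\lesssim\delta^{m-2}\|v\|_2^2,\qquad m=4,6 .
\end{equation}

Let $g(y)=\sn(2y)-2y$. The function $\phi=v+w$ solves $\partial_x\phi+\sn(2\phi)=q$ if
\begin{equation}\label{fix}
w=-G_1*g(v+w).
\end{equation}
For $w,\tilde w$ in the ball of radius $\|v\|_2$ in $H^1$ we have
\begin{align*}
|g(v+w)|&\lesssim|v|^3e^{2|v|}+|w|^3,\\
|g(v+w)-g(v+\tilde w)|&\lesssim\bigl(v^2e^{2|v|}+w^2+\tilde w^2\bigr)|w-\tilde w| .
\end{align*}
By \eqref{expint}, the $L^2$ norms of these expressions are $O(\delta^2\|v\|_2)$ and $O(\delta^2\|w-\tilde w\|_{H^1})$. Convolution with $G_1$ maps $L^2$ to $H^1$. So for small $\delta$, equation \eqref{fix} has a solution in the ball, and $\|w\|_{H^1}\lesssim\delta^2\|v\|_2$.

Now $\phi\in H^1$. If $\rho$ is defined from $\phi$ by \eqref{rho}, then $e^x\rho\,e^{\phi S}e_1$ solves \eqref{ZS} with $\lambda=1$ and has the Jost normalization at $-\infty$. Hence $\phi=\phi_-^1$. Finally,
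\[
\|\sn(\phi)-v\|_2\le\|w\|_2+\|\sn(\phi)-\phi\|_2\lesssim\delta^2\|v\|_2 .
\]
By \eqref{trace}, $\alpha(1)=2E_1(q)(1+O(\delta^2))$.
\end{proof}

The second criterion is designed for measures.

\begin{lemma}\label{meas}
Let $q\in\cS$ and $\|q\|_1\le L$. If $\sigma=-1$, assume also that for some $\ell>0$ and $0<m<\pi/2$
\begin{equation}\label{noconc}
\int_I|q|\le m\quad\text{for every interval $I$ of length $\ell$}.
\end{equation}
Then there are $K$ and $C$, depending only on $L,m,\ell$, such that $f=n_2/n_1$ satisfies
\[
|f(x,\lambda)|\le C,\qquad\bigl|\log|a(\lambda)|\bigr|\le CL,\qquad x\in\R,\quad\re\lambda\ge K .
\]
If $\sigma=1$, these bounds hold on all of $\Pi$ with $C=\tanh L$.
\end{lemma}

\begin{proof}
As long as $n_1\neq0$, we have $\partial_xf=-2\lambda f+\sigma q-qf^2$. Write $|f|=\sn(\vartheta)/\cs(\vartheta)$ with $\vartheta\ge0$ and $\vartheta(-\infty)=0$. Then, almost everywhere,
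\[
\partial_x\vartheta\le|q|-\re\lambda\ \sn(2\vartheta).
\]
For $\sigma=1$ this gives $\vartheta\le L$.

For $\sigma=-1$ choose $\eta>0$ with $m+2\eta<\pi/2$. Let $c>0$ be the minimum of $\sin2\vartheta$ on $[\eta,m+2\eta]$, and let $K=m/(c\ell)$. Suppose that $\re\lambda\ge K$ and that $\vartheta$ reaches $m+2\eta$. On some interval $I$ it then rises from $\eta$ to $m+2\eta$ while staying between these values. This gives the contradiction
\[
m+\eta\le\int_I|q|-Kc|I|\le m\bigl(1+|I|/\ell\bigr)-m|I|/\ell=m .
\]
So $n_1$ never vanishes and $|f|\le\tan(m+2\eta)$.

In both cases $\partial_x\log n_1=qf$, and integration gives the bound on $a$.
\end{proof}

\section{The IST transfer matrix}\label{s:ist}

For $q\in\cS$, problem \eqref{mKdV} has a unique global Schwartz solution $u$ \cite{Kato}. All the objects of Section \ref{s:weyl}, taken for the potential $u(\cdot,t)$, now depend on $t$. It is classical \cite{AKNS} that $a(\lambda)$ is conserved and that the matrix $(N_-,N_+)e^{(\lambda x-4\lambda^3t)J}$ solves $\partial_t\Psi=V\Psi$, where
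\[
V=(2\sigma\lambda u^2-4\lambda^3)J+(2\sigma u^3-\partial_x^2u-4\lambda^2u)S-2\lambda(\partial_xu)JS .
\]
In particular, the flow preserves $\cS(A,K)$.

\begin{definition}[IST transfer matrix]
Let $Y(t,\lambda)$ solve $\partial_tY=V(0,t,\lambda)Y$ with $Y(0,\lambda)=I$. We set
\[
\cT(t,\lambda)=e^{-\phi_-^1(0,t)S}\,Y(t,\lambda)\,e^{\phi_-^1(0,0)S}.
\]
\end{definition}

The matrix $V$ is traceless and polynomial in $\lambda$, and $V(-\lambda)=SV(\lambda)S^{-1}$. Hence $\cT$ is entire in $\lambda$, $\det\cT=1$, and
\begin{gather}
\cT(t,-\lambda)=S\,\cT(t,\lambda)\,S^{-1},\label{sym}\\
\cT(t,\lambda)=W(0,t,\lambda)\,e^{-4\lambda^3tJ}\,W(0,0,\lambda)^{-1}\qquad(\lambda\in\Pi,\ a(\lambda)\ne0).\label{link}
\end{gather}
We never estimate $V$, which is meaningless at our regularity. All bounds on $\cT$ come from \eqref{link} and the following lemma.

\begin{lemma}\label{growth}
Let $a$ be analytic in $\Pi$, with $\alpha=\sigma\log|a|\ge0$ on $\Pi$ and $\alpha\le A$ on $[1,\infty)$. Let $F$ be an entire matrix function with $F(-\lambda)=SF(\lambda)S^{-1}$ and, for some $\tau\ge0$,
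\begin{equation}\label{Fhyp}
\|F(\lambda)\|\le C_0\,\frac{|\lambda+1|^2}{\re\lambda}\,e^{\alpha(\lambda)+\tau|\lambda|^3},\qquad\lambda\in\Pi .
\end{equation}
Then, with $C$ depending only on $A$ and $C_0$,
\[
\log\|F(\lambda)\|\le C\log(2+|\lambda|)+C\tau(1+|\lambda|)^3,\qquad\lambda\in\mathbb C .
\]
\end{lemma}

\begin{proof}
For either sign of $\sigma$, the function $\alpha$ is nonnegative and superharmonic. For $r\ge1$ the map $\zeta=(\lambda-r)/(\lambda+r)$ takes $\Pi$ onto the unit disk, and the mean of $\alpha$ over that disk is at most $\alpha(r)\le A$. On $\Pi_r=\Pi\cap\{|\lambda|<r\}$ we have $|d\zeta/d\lambda|\ge1/(2r)$. Consequently
\[
\iint_{\Pi_r}\alpha\le4\pi r^2A .
\]
The mean of $\log(|\lambda+1|^2/\re\lambda)$ over $\Pi_r$ is $O(\log2r)$.

The function $\log^+\|F\|$ is subharmonic, and it is even because $S$ is orthogonal. Its value at $\lambda_0$ is at most its mean over the disk with center $\lambda_0$ and radius $1+|\lambda_0|$. That mean is at most four times its mean over $\Pi_r$ with $r=2(1+|\lambda_0|)$. Now apply \eqref{Fhyp}.
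\end{proof}

The following theorem is the heart of the argument.

\begin{theorem}[Stability of the Weyl matrix]\label{rigid}
Let $u_n,\tilde u_n$ be solutions with data $q_n,\tilde q_n\in\cS(A,1)$ such that $\|q_n-\tilde q_n\|_{H^{-1}}\to0$. Then for all $T>0$ and $\Lambda>1$,
\[
W_n(x,t,\kappa)-\tilde W_n(x,t,\kappa)\to0
\]
uniformly for $x\in\R$, $|t|\le T$ and $1\le\kappa\le\Lambda$.
\end{theorem}

\begin{proof}
Suppose not. Along a subsequence, the difference then stays away from zero at some points $(x_n,t_n,\kappa_n)$. The hypotheses are invariant under translating $q_n$ and $\tilde q_n$ together, so we may take $x_n=0$. We may also assume that $t_n\to t$.

For $2\times2$ matrices, $\|W^{-1}\|=\|W\|/|\det W|$. Moreover $(1+|a|^2)/|a|\le2e^\alpha$. So \eqref{W1} and \eqref{link} show that $\cT_n(t_n,\cdot)$ and $\tilde\cT_n(t_n,\cdot)$ satisfy \eqref{Fhyp} with $\tau=4T$ and a fixed $C_0$. By Lemma \ref{growth} they form a normal family on $\mathbb C$. Using Theorem \ref{bounds} as well, we pass to a subsequence along which
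\begin{align*}
\cT_n(t_n,\cdot)&\to\cT,& W_n(0,0,\cdot)&\to W^0,& W_n(0,t_n,\cdot)&\to W^1,\\
\tilde\cT_n(t_n,\cdot)&\to\tilde\cT,& \tilde W_n(0,0,\cdot)&\to\tilde W^0,& \tilde W_n(0,t_n,\cdot)&\to\tilde W^1 .
\end{align*}
The convergence is locally uniform, in $\mathbb C$ for the first column and in $\Pi$ for the others. It suffices to show that $W^1=\tilde W^1$.

By Lemma \ref{apriori}(3), interpolation and \eqref{direct}, $W^0=\tilde W^0$ on $[1,2]$, and hence on $\Pi$. The four limiting Weyl matrices therefore have the same determinant $a$. This function satisfies the assumptions of Lemma \ref{growth}, and the bounds \eqref{W1} and \eqref{W2} pass to the limit.

Consider the entire function $F=\cT\tilde\cT^{-1}$. It has determinant $1$ and the symmetry \eqref{sym}. Since $W^0=\tilde W^0$, the exponentials in \eqref{link} cancel:
\[
F=W^1(\tilde W^1)^{-1}\qquad\text{on }\Pi\cap\{a\ne0\}.
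\]
So $F$ satisfies \eqref{Fhyp} with $\tau=0$, and by Lemma \ref{growth} it is a polynomial. By \eqref{W2}, $\|F(\kappa)\|\lesssim\kappa^{1-\gamma}$ for $\kappa\ge1$. Hence $F$ is constant.

By \eqref{Wreal}, the first columns of $W^1(1)$ and $\tilde W^1(1)$ are positive multiples of $e_1$. Thus $Fe_1=ce_1$ with $c>0$. By \eqref{sym}, the constant matrix $F$ commutes with $S$, so $Fe_2=ce_2$ as well. Since $\det F=1$, we conclude that $F=I$.
\end{proof}

\section{Main results}\label{s:main}

The cube of a distribution in $H^{-1/2}$ is undefined, so we must say what a solution is. As in \cite{GRR,KV,HKV}, it is the limit of smooth solutions.

\begin{definition}[Natural solution]\label{nat}
Let $q$ satisfy Hypothesis \ref{hyp}. We call $u\in C(\R;H^{-1})$ the natural solution of \eqref{mKdV} if the following holds. Whenever a sequence $q_n$, contained in some $\cS(A,K)$, tends to $q$ in $H^{-1}$, the corresponding Schwartz solutions tend to $u$ in $C([-T,T];H^{-1})$ for every $T$.
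\end{definition}

There is clearly at most one natural solution.

\begin{theorem}[Main Theorem]\label{main}
Let $\sigma=\pm1$.
\begin{enumerate}
\item[(1)] Every $q$ subject to Hypothesis \ref{hyp} has a natural solution $u$, and $u(t)$ is bounded in $B^{-1/2}_{2,\infty}$ uniformly in $t\in\R$. The maps $q\mapsto u(t)$ form a group on each $\mathcal X(A,K)$. The map $q\mapsto u$ is continuous from $\mathcal X(A,K)$, with the $H^{-1}$ topology, to $C([-T,T];H^s)$ for all $T$ and all $s<-1/2$.
\item[(2)] Let $B$ be the closure of $\cS$ in $B^{-1/2}_{2,r}$, where $1\le r\le\infty$; for instance, $B=H^{-1/2}(\R)$. Then every $q\in B$ satisfies Hypothesis \ref{hyp}, its natural solution is bounded in $B$ uniformly in $t\in\R$, and the map $q\mapsto u$ is continuous from $B$ to $C([-T,T];B)$ for all $T$.
\item[(3)] Let $q$ be a finite real measure. If $\sigma=-1$, assume that $|q(\{x\})|<\pi/2$ for all $x$. Then $q$ satisfies Hypothesis \ref{hyp}. The solutions with data $q_n=\zeta_n*(1_{[-n,n]}q)$ converge to its natural solution, for any approximate identity $0\le\zeta_n\in C_0^\infty$.
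\end{enumerate}
\end{theorem}

\begin{proof}
(1) By scaling we may take $K=1$. Let $q_n\in\cS(A,1)$ be Cauchy in $H^{-1}$, and fix $T$ and $\Lambda$. Write $\phi_n^\kappa$ and $\rho_n^\kappa$ for the Pr\"ufer variables of $N_-$ for the potential $u_n(\cdot,t)$.

Apply Theorem \ref{rigid} to pairs of subsequences. It shows that $W_n$ is uniformly Cauchy on $\R\times[-T,T]\times[1,\Lambda]$. In the first column of \eqref{Wreal} we have $e^{-A}\le\rho_n^\kappa\le e^A$. The angle $\phi_n^\kappa-\phi_n^1$ is uniformly bounded there, is continuous in $\kappa$, and vanishes at $\kappa=1$. Hence
\begin{equation}\label{ucauchy}
\log\rho_n^\kappa\ \text{ and }\ \phi_n^\kappa-\phi_n^1\ \text{ are uniformly Cauchy on }\R\times[-T,T]\times[1,\Lambda].
\end{equation}

Next we show that nothing escapes to spatial infinity. Fix $\kappa\in[1,\Lambda]$. For each $n$, the function $\log\rho_n^\kappa$ is continuous in $t$ and monotone in $x$, and its limits as $x\to\pm\infty$ do not depend on $t$. By Dini's theorem these limits are attained uniformly for $|t|\le T$. By \eqref{ucauchy} they are attained uniformly in $n$ as well. In view of \eqref{rho}, this means that
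\begin{equation}\label{tight}
\lim_{X\to\infty}\ \sup_n\ \sup_{|t|\le T}\ \int_{|x|>X}\sn(\phi_n^\kappa)^2\,dx=0 .
\end{equation}
By Lemma \ref{apriori}(1), there is a partition $1=\kappa_0<\dots<\kappa_M=\Lambda$, independent of $n$, with $|\phi_n^{\kappa_{j+1}}-\phi_n^{\kappa_j}|\le1$. For either sign of $\sigma$, the inequality $|y-y'|\le1$ implies $|y-y'|\le2|\sn(y)|+2|\sn(y')|$. Therefore
\[
|\phi_n^\Lambda-\phi_n^1|\le4\sum_{j=0}^M|\sn(\phi_n^{\kappa_j})| .
\]
Together with \eqref{ucauchy} and \eqref{tight}, this shows that $\phi_n^\Lambda-\phi_n^1$ is Cauchy in $L^2\cap L^\infty$, uniformly for $|t|\le T$.

By Lemma \ref{apriori}(2), $\|\phi_n^\Lambda\|_{L^2\cap L^{p'}}\lesssim\Lambda^{-1/p'}$, and $\Lambda$ is arbitrary. So $\phi_n^1$ is Cauchy in $L^2\cap L^{p'}$, uniformly for $|t|\le T$. By \eqref{inverse}, $u_n$ is Cauchy in $C([-T,T];H^{-1})$.

Any two sequences allowed in Definition \ref{nat} can be interlaced within one set $\cS(A,K)$. Hence the limit $u$ does not depend on the sequence, and it is the natural solution. Clearly $u(t)\in\mathcal X(A,K)$, and the group law passes to the limit. The Besov bound follows from Lemma \ref{apriori}(3) and \eqref{besov}. By interpolation it upgrades the convergence to $H^s$ for every $s<-1/2$.

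For continuity, let $q^{(n)}\to q$ in $\mathcal X(A,K)$. Choose $q_n\in\cS(A,K)$ whose solution is within $1/n$ of that of $q^{(n)}$ in $C([-T,T];H^{-1})$. Then $q_n\to q$, so both sequences of solutions tend to $u$.

(2) Let $q_n\in\cS$ tend to $q$ in $B$. By \eqref{besov}, the sequences $(E_{2^j}(q_n)^{1/2})_{j\ge0}$ converge in $\ell^r$, or in $c_0$ if $r=\infty$. Their tails are therefore small uniformly in $n$. In particular, there is a $K\ge1$ such that $E_\kappa(q_n)\le\delta^2/2$ for all $n$ and all $\kappa\ge K$, with $\delta$ as in Lemma \ref{small}. By that lemma $q_n\in\cS(2\delta^2,K)$, so $q$ satisfies Hypothesis \ref{hyp}.

As long as $\sup_{\kappa\ge K}E_\kappa(u_n(t))\le\delta^2$, Lemma \ref{small} and the conservation of $\alpha$ give
\begin{equation}\label{envelope}
E_\kappa(u_n(t))\le\tfrac53E_\kappa(q_n)\le\tfrac56\delta^2,\qquad\kappa\ge K .
\end{equation}
The supremum is continuous in $t$, so \eqref{envelope} holds for all $t\in\R$. Also $E_\kappa\le KE_K$ for $1\le\kappa\le K$. This gives the uniform bound in $B$.

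Now consider the norm \eqref{besov} of $u_n(t)-u_{n'}(t)$. Each term tends to zero as $n,n'\to\infty$, uniformly for $|t|\le T$, by part (1). The tails are uniformly small by \eqref{envelope}. So $u_n$ converges in $C([-T,T];B)$. Continuity on all of $B$ follows by the approximation argument used in (1).

(3) We have $\|q_n\|_1\le|q|(\R)$, and $\hat q_n\to\hat q$ pointwise and boundedly. Hence $q_n\to q$ in $H^{-1}$. Also
\[
\sup_{|I|=\ell}\int_I|q_n|\le\sup_{|I|=\ell}|q|(I).
\]
As $\ell\to0$, the right side tends to the mass of the largest atom of $|q|$, or to $0$ if there are no atoms. So for $\sigma=-1$ condition \eqref{noconc} holds uniformly in $n$. By Lemma \ref{meas}, all the $q_n$ lie in one set $\cS(A,K)$.
\end{proof}

When the data vanish on a half-line, the natural solution is given by a Dyson formula of the kind obtained for KdV in \cite{GRR}.

\begin{theorem}\label{dyson}
Let $q$ be a measure as in Theorem \ref{main}(3), supported in $(-\infty,0]$. Then there are $K>0$ and a bounded analytic function $R$ on $\{\re\lambda>K\}$, the reflection coefficient of $q$, with the following property. For $h>K$ and $t>0$, let $\mathbb H(x,t)$ be the Hankel operator on $L^2(\R_+)$ with kernel $\Omega(2x+y+y',t)$, where
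\[
\Omega(y,t)=\frac1{2\pi i}\int_{h-i\infty}^{h+i\infty}R(\lambda)\,e^{8\lambda^3t-\lambda y}\,d\lambda .
\]
Then
\begin{equation}\label{det}
u(x,t)=-\sqrt\sigma\ \partial_x\log\frac{\det\bigl(1+\sqrt\sigma\,\mathbb H(x,t)\bigr)}{\det\bigl(1-\sqrt\sigma\,\mathbb H(x,t)\bigr)} .
\end{equation}
For $t>0$ the function $u$ is a smooth classical solution of the equation in \eqref{mKdV}. It extends meromorphically in $x$ to $\mathbb C$, with no real poles.
\end{theorem}

\begin{proof}
Take the mollifiers $\zeta_n$ with support in $(-\infty,0]$. Then $q_n\in C_0^\infty$ vanishes on $\R_+$. Let $R_n(\lambda)=f_n(0,\lambda)$, with $f$ and $K$ as in Lemma \ref{meas}, and rescale so that $K=1$. For $\re\lambda\ge1$ the functions $a_n$ are bounded away from zero and the $R_n$ are uniformly bounded.

At $x=0$ we have $N_+=e_2$, so the second column of $W_n(0,\kappa)$ determines the gauge factor. By \eqref{direct}, the vectors $N_-(0,\kappa)=a_n(\kappa)(1,R_n(\kappa))^T$ therefore converge for $1\le\kappa\le2$. By Vitali's theorem, $R_n\to R$ locally uniformly in $\re\lambda>1$.

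For the smooth data $q_n$, formula \eqref{det} with $R_n$ in place of $R$ is classical. It is the determinant form \cite{Pop} of the solution
\[
u_n(x,t)=2\sigma\bigl[(1-\sigma\mathbb H_n^2)^{-1}\Omega_n(2x+\cdot\,,t)\bigr](0)
\]
of the Marchenko equation \cite{AKNS}, with the contour taken beyond all zeros of $a_n$. This contour is admissible because $u_n(\cdot,t)$ decays faster than any exponential at $+\infty$ \cite{Kato}.

The operator $\mathbb H_n$ is an integral of the rank one operators with kernels $e^{-\lambda(y+y')}$, each of trace norm $1/(2h)$. The weight $|e^{8\lambda^3t}|$ is Gaussian along the contour. By dominated convergence, $\mathbb H_n\to\mathbb H$ in trace norm, together with all derivatives in $x$ and $t$, locally uniformly in $x\in\mathbb C$ and $t>0$. In particular both determinants in \eqref{det} are entire in $x$.

For real $x$ the operator $\mathbb H$ is selfadjoint, so the determinants do not vanish if $\sigma=-1$. If $\sigma=1$, the contour for $\mathbb H_n$ can be moved to the imaginary axis. Lemma \ref{meas} then gives $\|\mathbb H_n\|\le\tanh|q|(\R)$, so $\|\mathbb H\|<1$. In both cases $u_n$ converges in $C^\infty_{\mathrm{loc}}(\R\times\R_+)$ to the right side of \eqref{det}. By Theorem \ref{main}(3), this limit is $u$.
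\end{proof}

We close with comments on the scope of these results.

\begin{remark}
In the focusing case the exponent $-1/2$ cannot be lowered, and some restriction on the atoms is necessary. The solitons $u_n=n\operatorname{sech}(nx-n^3t)$ have data converging to $\pi\delta_0$ in $H^s$ for every $s<-1/2$. For $t\ne0$ they tend to zero weakly but not in norm; cf.\ \cite{BPS}.
\end{remark}

\begin{remark}
The bound in Theorem \ref{main}(2) depends on the frequency $K$ beyond which $q$ is small, and not on $\|q\|_B$ alone. This is why the theorem is compatible with the focusing example of \cite{HKV}. If $\|q\|_B$ is small, one can take $K=1$, and \eqref{envelope} gives $\sup_t\|u(t)\|_B\lesssim\|q\|_B$.
\end{remark}

\begin{remark}
Since $E_\kappa(q)\le\|q\|_1^2/4$, the space $L^1(\R)$ embeds continuously in the space $B$ with $r=\infty$. So the solution depends continuously on integrable data of any size, with values in a critical space.
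\end{remark}

\begin{remark}
In the geometric picture of \cite{GP}, an atom of mass $m$ is a corner at which the tangent turns by $2m$. The condition $|m|<\pi/2$ thus allows every corner except a cusp. By Theorem \ref{dyson}, the curvature of any polygonal line with finitely many corners and no cusps evolves into a real analytic function for $t>0$. For $q=m\delta_0$ we have $a=\cs(m)$ and $R=\sigma\sn(m)/\cs(m)$. Then $\Omega$ is a rescaled Airy function, and \eqref{det} is a self-similar solution of Painlev\'e II type; cf.\ \cite{PV}.
\end{remark}

\begin{remark}
Uniqueness in Theorem \ref{main} means uniqueness of the continuous extension of the Schwartz flow. Outside the setting of Theorem \ref{dyson}, we do not prove that $u^3$ is locally integrable at the endpoint, and we make no claim of uniqueness among distributional solutions. For recent work on intrinsic notions of solution at low regularity, see \cite{Ouy}.
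\end{remark}

\begin{thebibliography}{99}
\bibitem{AKNS} M. Ablowitz, D. Kaup, A. Newell and H. Segur, \emph{The inverse scattering transform---Fourier analysis for nonlinear problems}, Stud. Appl. Math. 53 (1974).
\bibitem{BC} R. Beals and R. Coifman, \emph{Scattering and inverse scattering for first order systems}, Comm. Pure Appl. Math. 37 (1984).
\bibitem{Ben} C. Bennewitz, \emph{A proof of the local Borg--Marchenko theorem}, Comm. Math. Phys. 218 (2001).
\bibitem{BD} R. Bessonov and S. Denisov, \emph{Sobolev norms of $L^2$-solutions to the nonlinear Schr\"odinger equation}, Pacific J. Math. 331 (2024).
\bibitem{BPS} B. Birnir, G. Ponce and N. Svanstedt, \emph{The local ill-posedness of the modified KdV equation}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 13 (1996).
\bibitem{CCT} M. Christ, J. Colliander and T. Tao, \emph{Asymptotics, frequency modulation, and low regularity ill-posedness for canonical defocusing equations}, Amer. J. Math. 125 (2003).
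\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, \emph{Sharp global well-posedness for KdV and modified KdV on $\R$ and $\mathbb T$}, J. Amer. Math. Soc. 16 (2003).
\bibitem{CC} S. Correia and R. C\^ote, \emph{Perturbation at blow-up time of self-similar solutions for the modified Korteweg--de Vries equation}, Arch. Ration. Mech. Anal. 248 (2024).
\bibitem{CCV} S. Correia, R. C\^ote and L. Vega, \emph{Self-similar dynamics for the modified Korteweg--de Vries equation}, Int. Math. Res. Not. (2021).
\bibitem{GP}
\end{thebibliography}
\vspace{-2em}
\renewcommand{\refname}{}
\begin{thebibliography}{99}\setcounter{enumiv}{9}
\bibitem{GP} R. Goldstein and D. Petrich, \emph{The Korteweg--de Vries hierarchy as dynamics of closed curves in the plane}, Phys. Rev. Lett. 67 (1991).
\bibitem{GRR} S. Grudsky, C. Remling and A. Rybkin, \emph{The inverse scattering transform for the KdV equation with step-like singular Miura initial profiles}, J. Math. Phys. 56 (2015).
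\bibitem{GV} A. Gr\"unrock and L. Vega, \emph{Local well-posedness for the modified KdV equation in almost critical $\widehat{H^r_s}$-spaces}, Trans. Amer. Math. Soc. 361 (2009).
\bibitem{Guo} Z. Guo, \emph{Global well-posedness of Korteweg--de Vries equation in $H^{-3/4}(\R)$}, J. Math. Pures Appl. 91 (2009).
\bibitem{HKV} B. Harrop-Griffiths, R. Killip and M. Vi\c san, \emph{Sharp well-posedness for the cubic NLS and mKdV in $H^s(\R)$}, Forum Math. Pi 12 (2024).
\bibitem{Kato} T. Kato, \emph{On the Cauchy problem for the (generalized) Korteweg--de Vries equation}, Adv. Math. Suppl. Stud. 8 (1983).
\bibitem{KPV93} C. Kenig, G. Ponce and L. Vega, \emph{Well-posedness and scattering results for the generalized Korteweg--de Vries equation via the contraction principle}, Comm. Pure Appl. Math. 46 (1993).
\bibitem{KPV01} C. Kenig, G. Ponce and L. Vega, \emph{On the ill-posedness of some canonical dispersive equations}, Duke Math. J. 106 (2001).
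\bibitem{KV} R. Killip and M. Vi\c san, \emph{KdV is well-posed in $H^{-1}$}, Ann. of Math. 190 (2019).
\bibitem{KVZ} R. Killip, M. Vi\c san and X. Zhang, \emph{Low regularity conservation laws for integrable PDE}, Geom. Funct. Anal. 28 (2018).
\bibitem{Kish} N. Kishimoto, \emph{Well-posedness of the Cauchy problem for the Korteweg--de Vries equation at the critical regularity}, Differential Integral Equations 22 (2009).
\bibitem{KT} H. Koch and D. Tataru, \emph{Conserved energies for the cubic nonlinear Schr\"odinger equation in one dimension}, Duke Math. J. 167 (2018).
\bibitem{Ouy} Z. Ouyang, \emph{Unconditional uniqueness of KdV and mKdV Green solutions at low regularity}, arXiv:2611.09885.
\bibitem{PV} G. Perelman and L. Vega, \emph{Self-similar planar curves related to modified Korteweg--de Vries equation}, J. Differential Equations 235 (2007).
\bibitem{Pop} C. P\"oppe, \emph{Construction of solutions of the sine-Gordon equation by means of Fredholm determinants}, Physica D 9 (1983).
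\bibitem{Rem} C. Remling, \emph{Toda maps, cocycles, and canonical systems}, J. Spectr. Theory 9 (2019).
\bibitem{Wad} M. Wadati, \emph{B\"acklund transformation for solutions of the modified Korteweg--de Vries equation}, J. Phys. Soc. Japan 36 (1974).
\end{thebibliography}

\end{document}
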